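\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,xspace,algorithm}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\LOCAL}{\textsf{LOCAL}\xspace}
\newcommand{\CONGEST}{\textsf{CONGEST}\xspace}
\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}

\title{Distributed Coloring in CONGEST in $\Ot(\log^{4/3}\log n)$ Rounds,\\ via a Reduction to LOCAL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized \CONGEST algorithm that solves $(\deg+1)$-list coloring, and hence $(\Delta+1)$-list coloring, in $\Ot(\log^{4/3}\log n)$ rounds with high probability. Halld\'orsson, Kuhn, Maus, and Tonoyan solved the latter problem in $O(\log^5\log n)$ rounds. The best bounds published since then are $O(\log^3\log n)$ in \CONGEST and $\Ot(\log^{5/3}\log n)$ in the \LOCAL model, where message size is unbounded.

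The main ingredient is a black-box reduction between the two models. Any deterministic $T(n)$-round \LOCAL algorithm for the correspondence version of the problem gives a randomized \CONGEST algorithm with $(T(\log n)+\log\log n)\cdot\poly(\log\log\log n)$ rounds. We complement the reduction with such a \LOCAL algorithm for which $T(n)=\Ot(\log^{4/3}n)$.
\end{abstract}

\section{Introduction}

The nodes of an $n$-node network $G=(V,E)$ with maximum degree $\Delta$ communicate with their neighbors in synchronous rounds. Each node has a list of colors and must choose one that no neighbor chooses. In \emph{$(\Delta+1)$-list coloring} the lists have size $\Delta+1$. In the more general \emph{$(\deg+1)$-list coloring} problem, the list of a node is only one longer than its degree. Messages are unbounded in the \LOCAL model and have $O(\log n)$ bits in the \CONGEST model.

\paragraph{Distributed Coloring, State of the Art.}
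Repeated random color trials solve these problems in $O(\log n)$ rounds in either model. Halld\'orsson, Kuhn, Maus, and Tonoyan~\cite{HKMT} gave the first sublogarithmic \CONGEST algorithm for $(\Delta+1)$-list coloring. Its runtime of $O(\log^5\log n)$ matched the best \LOCAL bound of the time. The published bounds in the two models have since separated: they are $O(\log^3\log n)$ in \CONGEST~\cite{HNT21} and $\Ot(\log^{5/3}\log n)$ in \LOCAL~\cite{GG24}. Here $\Ot(f)$ stands for $f\cdot\poly(\log f)$. Each advance in \LOCAL has so far needed its own adaptation to small messages, which suggests the following question.

\begin{quote}\it
Does limited bandwidth slow down randomized coloring, or can every fast \LOCAL algorithm be matched in \CONGEST?
\end{quote}

\paragraph{Our Main Contribution.}
We improve on both published bounds.

\begin{theorem}\label{thm:main}
There is a randomized \CONGEST algorithm that solves $(\deg+1)$-list coloring, and hence $(\Delta+1)$-list coloring, with colors from a space of size $\poly(n)$, in $\Ot(\log^{4/3}\log n)$ rounds w.h.p.\footnote{That is, with probability at least $1-n^{-c}$ for any desired constant $c$.}
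\end{theorem}

This follows from two results. The first answers the question for all runtimes down to $\log\log n$. It refers to \emph{correspondence coloring}~\cite{DP}, the version of list coloring in which each edge has its own matching of conflicting colors (Definition~\ref{def:corr}).

\begin{theorem}\label{thm:transfer}
Suppose that $(\deg+1)$-correspondence coloring on graphs with at most $N$ nodes and IDs from $[N^3]$ has a deterministic $T(N)$-round \LOCAL algorithm. Then the problem of Theorem~\ref{thm:main} can be solved w.h.p.\ in
\[
\big(T(\lceil\log n\rceil)+\log\log n\big)\cdot\poly(\log\log\log n)
\]
\CONGEST rounds. For $(\Delta+1)$-coloring, and for lists from a space of size $\poly(\log n)$, it suffices that the \LOCAL algorithm solves $(\deg+1)$-list coloring.
\end{theorem}

\begin{theorem}\label{thm:local}
There is a deterministic \LOCAL algorithm for $(\deg+1)$-correspondence coloring that takes $\Ot(\log^{4/3}N)$ rounds on graphs with at most $N$ nodes.
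\end{theorem}

A randomized \LOCAL algorithm with $O(\log^\gamma\log n)$ rounds yields a deterministic one with $O(\log^\gamma N)$ rounds~\cite{CKP}. So for every $\gamma\ge1$, Theorem~\ref{thm:transfer} also carries randomized \LOCAL algorithms over to \CONGEST, with the same exponent.

We do not determine the complexity of the problem. In particular, we do not reach $\Ot(\log\log n)$ rounds, although by Theorem~\ref{thm:transfer} a deterministic $\Ot(\log N)$-round \LOCAL algorithm would now suffice for that. Our algorithms also make use of the unbounded local computation that both models allow.

\paragraph{History of Coloring in the \LOCAL Model.}
Barenboim, Elkin, Pettie, and Schneider~\cite{BEPS} introduced \emph{shattering} to the area: a randomized phase leaves uncolored components of size $\poly(\log n)$, and a deterministic algorithm colors them. The randomized phase now takes $O(\log^*n)$ rounds~\cite{CLP,HKNT}. The deterministic complexity dropped to $\poly(\log n)$ in~\cite{RG}, to $O(\log^2\Delta\log n)$ in~\cite{GK}, and to $\Ot(\log^{5/3}n)$ in~\cite{GG24}. Balliu et al.~\cite{LB} recently proved a randomized lower bound of $\Omega(\sqrt{\log\log n/\log\log\log n})$.

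\paragraph{State of the Art in the \CONGEST Model.}
Nodes of sufficiently large polylogarithmic degree can be colored in $O(\log^*n)$ rounds~\cite{HNT21,HNT22}. The difficulty thus lies in the shattered components. These have been colored either through a network decomposition~\cite{Gha19,HKMT} or by the rounding algorithm of~\cite{GK}. For $(\deg+1)$-list coloring with a large color space, \cite{HNT22} obtains $O(\log^5\log n)$ rounds.

\section{Technical Overview}

Write $N=\lceil\log n\rceil$ and $L=\lceil\log N\rceil$. A suitable color trial leaves components with at most $N$ nodes, while a message has $\Theta(N)$ bits. We would like every node to gather its surroundings and run the \LOCAL algorithm. Two obstacles stand in the way.

\paragraph{Gathering with Long Identifiers.}
The \textbf{first obstacle} is that a single ID fills a message. Short random names collide with probability far above $1/\poly(n)$, and performing many equality tests with such a small error needs much interaction~\cite{HPZZ}. We instead exchange \emph{views}, as in anonymous networks~\cite{YK,Tani}. One uniquely named node nearby lets a node reconstruct its surroundings exactly. The nodes whose names collide have total name length $O(N)$, w.h.p., so we redistribute the name lengths between attempts. After $O(\log L)$ attempts, every node has succeeded.

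\paragraph{Shrinking Dense Components.}
The \textbf{second obstacle} is that the edges and lists of a dense component do not fit into a message. Suppose a component has at most $N/M^{16}$ nodes. Then any subgraph with few edges per node does fit, and edge-disjoint subgraphs can be gathered \emph{in parallel, each over its own edges}. We use this to derandomize one color trial in $\Ot(1)\cdot L/\log M$ rounds. Thus $O(\log M)$ trials take $\Ot(L)$ rounds and shrink the component by a factor $M$, which lets us continue with a polynomially larger $M$.

\paragraph{Choosing Seeds without Agreement.}
To derandomize, we let the nodes read their random choices from a fixed table, at a position called the seed. In any given input, few seeds are bad. Each node rules these out by inspecting a ball around it, and then takes \emph{any} remaining seed, regardless of what the others take. This costs a union bound over $O(L)$ bits per seed. The cost is affordable when one seed controls many choices, either because a node picks many colors or because many nodes share the seed. Fixing a table by a union bound over all inputs follows~\cite{CKP}, and we combine it with ball growing~\cite{Awe}. Passing to a few sampled colors per node is in the spirit of palette sparsification~\cite{ACK}.

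\paragraph{The \LOCAL Algorithm.}
Where balls grow slowly, seeds can be checked within a small radius, so each trial is fast. Where balls grow quickly, very large groups of nodes can share a seed. One check then derandomizes many trials at once.

\section{Top Level Algorithm and Paper Outline}

\begin{algorithm}[H]\caption{Main Algorithm}
\begin{algorithmic}[1]
\STATE Step 1: shatter $G$ into components with at most $N$ nodes (Sec.~\ref{sec:shatter}).
\STATE Step 2: reduce each component to $N/L^{64}$ uncolored nodes (Sec.~\ref{sec:stages}), and set $M=L^4$.
\WHILE{$M^{16}\le N$}
\STATE Step 3: reduce each component from $N/M^{16}$ to $N/M^{17}$ uncolored nodes (Sec.~\ref{sec:stages}).
\STATE Set $M=\lfloor M^{17/16}\rfloor$.
\ENDWHILE
\end{algorithmic}
\end{algorithm}

Sections~\ref{sec:sim}--\ref{sec:trial} develop the tools for Step~3. Section~\ref{sec:local} proves Theorem~\ref{thm:local}.

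\begin{proof}[Proof of Theorems~\ref{thm:transfer} and~\ref{thm:main}]
By Theorem~\ref{thm:local} we may assume $T(N)\le L^{3/2}$. Steps 1 and 2 take $\Ot(L)$ rounds (Lemmas~\ref{lem:pre} and~\ref{lem:boost}). Step~3 is executed $O(\log L)$ times and takes $\Ot(T(N)+L)$ rounds each time (Lemma~\ref{lem:stage}). When the loop ends, each component has fewer than one uncolored node. This proves Theorem~\ref{thm:transfer}. Substituting Theorem~\ref{thm:local} gives Theorem~\ref{thm:main}.
\end{proof}

\section{Definitions and Notation}

Logarithms are binary, $N$ is sufficiently large, and $L=\lceil\log N\rceil$. In statements about \CONGEST, $N=\lceil\log n\rceil$. From here on $\Ot$ hides factors $\poly(\log L)$. A \emph{word} has $O(L)$ bits, and $B(v,r)$ is the ball of radius $r$ around $v$. The constant $\kappa$ controls the error probability: each random step in a component fails with probability $O(2^{-\kappa N/2})$, which permits a union bound over all steps and components.

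\begin{definition}\label{def:corr}
In \emph{$(\deg+1)$-correspondence coloring}, every node $v$ has a palette $\Psi(v)$ with $|\Psi(v)|>\deg(v)$. Every edge $uv$ has a partial matching between $\Psi(u)$ and $\Psi(v)$, known to both endpoints. Matched colors \emph{conflict}. Each node must choose a color from its palette so that no two chosen colors conflict.
\end{definition}

List coloring is the case in which equal colors are matched. When a node is colored, its neighbors delete the conflicting colors. Any set of uncolored nodes therefore induces an instance again. Degrees count uncolored neighbors. To \emph{trim} a palette is to cut it down to $\deg(v)+1$ colors.

Our \LOCAL algorithms are deterministic and run on graphs with at most $N$ nodes and IDs of $O(N)$ bits. An algorithm for IDs from $[N^3]$ works in this setting at the cost of a factor $O(\log^*N)$. Indeed, Linial's algorithm~\cite{Linial} colors a power of the graph with $O(N^2)$ colors, and for locally checkable problems such locally distinct IDs suffice. We use three further known results.

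\begin{fact}[{\cite[Theorem 1]{HNT22}}]\label{f:hnt}
On graphs with at most $n$ nodes and minimum degree at least $\log^7n$, $(\deg+1)$-list coloring can be solved w.h.p.\ in $O(\log^*n)$ \CONGEST rounds.
\end{fact}

\begin{fact}\label{f:mis}
In \LOCAL, a maximal independent set can be computed in $O(\log^2\Delta\cdot L)$ rounds~\cite{FGGKR}. An independent set that has a member within distance $O(\log L)$ of every node can be computed in $\Ot(L)$ rounds~\cite{GG24}.
\end{fact}

\begin{fact}[{\cite{FGGKR}, as stated in \cite[Lemma 2.2]{GG26}}]\label{f:round}
Consider a graph of independent random variables, with a proper $\zeta$-coloring, in which every positive probability is at least $\lambda\le1/2$. Let $U$ and $C$ be sums of locally known nonnegative terms, each depending on one variable or on two adjacent variables. If $\E C\le\E U/2$, then values with $U-C\ge0.9(\E U-\E C)$ can be computed in $O(\log^2(1/\lambda)+\log(1/\lambda)\log^*\zeta)$ \LOCAL rounds.
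\end{fact}

The algorithm of Fact~\ref{f:round} breaks symmetry by the given coloring alone. Adding the constant $2\E C$ to $U$, term by term, removes the hypothesis $\E C\le\E U/2$ and gives values with
\begin{equation}\label{eq:round}
U-C\ \ge\ 0.9\,\E U-1.1\,\E C .
\end{equation}

\section{Step 1: Shattering to Logarithmic Size}\label{sec:shatter}

In an \emph{ordered trial}, the uncolored nodes are ordered by increasing palette size, with ties broken by ID. Each node becomes active with probability $1/2$ and then picks a uniformly random color from its palette. It keeps the color unless it conflicts with the pick of an earlier neighbor.

\begin{lemma}\label{lem:ordered}
For every set $S$ of uncolored nodes, the probability that $t$ ordered trials color no node of $S$ is at most $e^{-t|S|/32}$.
\end{lemma}
\begin{proof}
It suffices to treat one trial. Let $p_v=|\Psi(v)|$, and let $a_v$ be the number of active earlier neighbors of $v$. Put $Y=\sum(1-a_v/p_v)$, summed over the active $v\in S$, and note that $Y\ge0$. Fix the active nodes and reveal the picks in order. No node of $S$ is colored with probability at most $\prod a_v/p_v\le e^{-Y}\le e^{-Y/4}$.

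We have $\E Y\ge|S|/4$. Changing whether $u$ is active changes $Y$ by at most
\[
c_u=[u\in S]+\sum_{v\in S\text{ a later neighbor of }u}1/p_v .
\]
Later nodes have $p_v\ge p_u>\deg(u)$, so $c_u\le2$. Also $\sum_uc_u\le2|S|$, and hence $\sum_uc_u^2\le4|S|$. Lemma~\ref{lem:mcd} gives $\E e^{-Y/4}\le e^{-|S|/16+|S|/32}$.
\end{proof}

\begin{lemma}\label{lem:pre}
In $O(L)$ \CONGEST rounds, w.h.p., $(\deg+1)$-list coloring reduces to $(\deg+1)$-correspondence coloring on components with at most $N$ nodes and palettes of size at most $N$. In the two special cases of Theorem~\ref{thm:transfer}, the result is a list coloring instance whose colors are single words.
\end{lemma}
\begin{proof}
Consider the subgraph induced by the nodes of degree at least $\log^8n$, and put $d=\lceil\log^7(n^2)\rceil$. A node with fewer than $d$ neighbors in this subgraph simulates a clique of $d+1$ virtual nodes with lists $[d+2]$. It attaches to just enough of them to have degree $d$, which its list can afford. The resulting graph has at most $n^2$ nodes, so Fact~\ref{f:hnt} colors it.

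The remaining graph has maximum degree $\Delta'<\log^8n$, and therefore at most $n(e\Delta')^N$ connected sets of $N$ nodes. By Lemma~\ref{lem:ordered}, w.h.p.\ none of them stays entirely uncolored through $O(L)$ ordered trials. Now trim the palettes.

If colors are single words, neighbors exchange palettes and we are done. This covers $(\Delta+1)$-coloring, where we start from the lists $[\deg(v)+1]$.

Otherwise, the endpoints of each edge look for a prime modulo which each of the two palettes has distinct residues. Each endpoint rejects $O(N^3)$ primes. They perform a binary search among the first $N^4$ primes, always keeping a half in which their two rejection counts sum to less than its size. They then exchange residues and match the colors with equal residues. This takes $O(L)$ rounds. Equal colors are matched, so any solution of the new instance is a proper list coloring.
\end{proof}

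From now on we consider one component. A node refers to its colors by their indices, so it can send any subset of its palette in one round, as a bit vector.

\section{Simulating LOCAL Algorithms on Small Graphs}\label{sec:sim}

A subgraph $H$ of the component, with inputs at its nodes, is \emph{small} if its numbers of nodes, edges, and input words sum to at most $N/L^4$. The original IDs are not part of the input. In this section, distances refer to $H$.

Given weights $w(u)\ge0$, each node $u$ draws a uniformly random \emph{name} of $2L+\lceil\kappa Nw(u)\rceil$ bits. Let $D$ be the set of nodes that share their name with another node.

\begin{lemma}\label{lem:names}
W.h.p., $w(D)<1$.
\end{lemma}
\begin{proof}
Reveal the names one at a time. Let $\ell_u=\lceil\kappa Nw(u)\rceil$, and let $Z$ be the sum of $\ell_u$ over the nodes that repeat an earlier name. Given the earlier names, $u$ repeats one with probability at most $N2^{-2L-\ell_u}\le2^{-\ell_u}/N$. Thus $\E2^Z\le(1+1/N)^N\le e$, and $Z<\kappa N/2$ w.h.p. Equal names have equal lengths, so $\kappa Nw(D)\le2Z$.
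\end{proof}

\begin{lemma}[simulation]\label{lem:sim}
Let $H$ be small, let $\mathcal A$ be an $R$-round \LOCAL algorithm that may also read the names, and let $\rho+2R\le L^3$. For any constant $w_0$, there is an $O(\rho+R)$-round \CONGEST procedure on $H$, in which some nodes may \emph{overflow}, with the following properties.
\begin{enumerate}
\item[(i)] If $v$ overflows, then $w(B(v,\rho+2R))>w_0$.
\item[(ii)] For some assignment of distinct IDs to $H$, every node that does not overflow and is within distance $\rho$ of a node outside $D$ computes its output under $\mathcal A$.
\end{enumerate}
\end{lemma}
We call the nodes in (ii) \emph{reliable}. A node does not know whether it is reliable.

\begin{proof}
The \emph{view} $V_0(v)$ consists of the name, input, and degree of $v$. The view $V_{j+1}(v)$ consists of $V_0(v)$ and, for each port of $v$ leading to a neighbor $u$, the reverse port number and $V_j(u)$. In step $j$, every node sends $V_j(v)$ to its neighbors.

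A view is encoded by a table of the distinct names in it and, for each depth, a list of the distinct subviews of that depth. These refer to names and to shallower subviews by one-word pointers. Distinct subviews of one depth belong to distinct nodes. Hence the lists take $O(L^3\cdot N/L^4)$ words in total, which is $O(N)$ bits.

A node overflows if the names in its view have total length above $N+\kappa Nw_0$, or if a neighbor has reported an overflow. It then sends only that report. All messages have $O(N)$ bits, and we stop at depth $\rho+2R$. If $v$ overflows, the names in $B(v,\rho+2R)$ exceed the length limit. Since $(2L+1)|V(H)|\le N$, this gives (i).

Let $v$ be as in (ii), let $z\notin D$ be within distance $\rho$ of $v$, and let $u\in B(v,R)$. We claim that no other node $u'$ has $V_{\rho+R}(u')=V_{\rho+R}(u)$. Take a shortest path from $u$ to $z$. From $u'$, the same ports lead to a node with the name of $z$, hence to $z$, and the reverse ports agree as well. Following them back from $z$ shows that $u'=u$.

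Use a canonical encoding of $V_{\rho+R}(u)$ as the ID of $u$ whenever this view is unique and respects the length limit. Give all other nodes unused IDs. From $V_{\rho+2R}(v)$, the node $v$ learns the ID, name, and input at the end of every walk of length at most $R$. These determine its output. A node whose data fit no valid instance outputs nothing.
\end{proof}

We next make up for the unreliable nodes. Suppose that some nodes of $H$ are \emph{pending}. A \emph{pass} simulates an $R$-round \LOCAL algorithm and then runs an $O(R)$-round \CONGEST check, which settles some pending nodes. We require that the check settles $v$ whenever all of $B(v,R)$ is reliable. The inputs may change between passes, provided that $H$ stays small.

\begin{lemma}\label{lem:passes}
If $R\le L^2$, then $O(\log L)$ passes settle all pending nodes w.h.p., in $\Ot(R)$ rounds.
\end{lemma}
\begin{proof}
We maintain weights $\mu$ and globally known numbers $S$ and $\rho$ such that
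\[
\mu(V(H))\le S\qquad\text{and}\qquad\mu(B(v,\rho))\ge1\quad\text{for every pending }v .
\]
Initially $\mu\equiv1$, $S=N$, and $\rho=0$. Run a pass with $w=\mu/\sqrt S$, with $w_0=5$, and with $\rho+R$ in place of $\rho$ in Lemma~\ref{lem:sim}. A node $v$ that stays pending is of one of two kinds, and flooding tells it which.
\begin{itemize}
\item Some node of $B(v,R)$ overflowed. Then $w(B(v,\rho+4R))>1$.
\item No node of $B(v,R)$ overflowed. Then $B(v,\rho)\subseteq D$, since otherwise all of $B(v,R)$ is reliable.
\end{itemize}
Let $Z$ be the set of nodes within distance $\rho$ of a node of the second kind. It is also found by flooding. As $Z\subseteq D$, Lemma~\ref{lem:names} gives $\mu(Z)<\sqrt S$. The invariant is therefore restored by
\[
\mu'=w+\mu\cdot\mathbf 1_Z,\qquad S'=2\sqrt S,\qquad\rho'=\rho+4R .
\]
Each pass halves $\log(S/4)$, so after $O(\log L)$ passes we have $S\le5$ and $\rho=O(R\log L)$. Run a last pass with $w=\mu$. No node overflows, and no ball of weight at least $1$ lies in $D$. Hence every pending node is settled.
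\end{proof}

\begin{corollary}\label{cor:sim}
Suppose the component has at most $N/M^{16}$ uncolored nodes, where $M\ge L^4$, and that $T(N)\le L^{3/2}$. The following can be done w.h.p.\ in \CONGEST.
\begin{enumerate}
\item[(i)] In $\Ot(T(N)+1)$ rounds, color any given set of nodes of degree below $M^7$.
\item[(ii)] In $\Ot(L)$ rounds, cover the nodes of degree at least $M^7$ by vertex-disjoint trees of uncolored nodes, each with depth $O(\log L)$ and at least $M^7$ nodes.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Trim the palettes. The given set induces a graph $H$ with $O(M^{14})$ input words per node, so $H$ is small. A pass runs the $T(N)$-round algorithm, adapted to long IDs, on the instance induced by the pending nodes. A node keeps its output if it lies in its palette and conflicts with no neighbor's output.

(ii) Each node of degree at least $M^7$ puts $M^7$ of its edges into $H$, and is pending until it is covered. Call a node \emph{free} if it is in no tree at the start of the pass. Let $P$ be the set of pending nodes whose $H$-neighbors are all free.

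The \LOCAL algorithm works in the subgraph of $H$ induced by the free nodes. By Fact~\ref{f:mis}, applied to the square of this subgraph restricted to $P$, it finds roots in $P$ with pairwise distance at least $3$, such that all of $P$ is within distance $\beta=O(\log L)$ of a root. It then grows a breadth-first forest of depth $\beta$. Each root receives all its neighbors, so each tree has at least $M^7$ nodes.

The check follows the claimed parent pointers among free nodes down to depth $\beta$, and accepts the trees with at least $M^7$ nodes. For $R\ge2\beta$, this settles every $v\in P$ for which $B(v,R)$ is reliable. Each uncovered pending node outside $P$ attaches to a neighbor that is not free, which increases depths by at most one per pass.
\end{proof}

\section{Choosing Seeds from a Fixed Table}\label{sec:seeds}

Consider a graph with at most $N$ nodes and disjoint sets of nodes called \emph{groups}. Each group has a \emph{key} of $O(N)$ bits, and keys need not be distinct. Each group is to receive a \emph{tape}, an element of a fixed finite set that specifies the random choices of its members.

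A \emph{term} is a real function of the tapes of a set of groups, its \emph{scope}. One group in the scope is its \emph{owner}. Two groups are adjacent if they lie in a common scope. Let $h$ bound the distance between nodes of equal or adjacent groups. A fixed rule derives the groups, keys, and terms from an input of at most $N^4$ bits, and each term depends only on the input within distance $O(h)$ of its owner.

A \emph{table} assigns a tape to every \emph{cell} (key, seed), where seeds range over $[N^8]$. A group that chooses a seed receives the tape in the cell given by its key and that seed.

\begin{lemma}[seed selection]\label{lem:seed}
For each rule there is a table $\Omega$ with the following property. Suppose that every ball of radius $r$ in the graph of groups contains at most $g^r$ groups. Then in $O(rh)$ \LOCAL rounds each group can compute a set of at most $N^6$ \emph{forbidden} seeds such that the following holds.

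Let every group in a set $W$ choose any seed that is not forbidden for it. Let $A\subseteq W$, and let $F$ be the set of terms with owner in $A$ and scope in $W$. If, for these seeds and a uniformly random table,
\begin{equation}\label{eq:moment}
\E\exp\Big(\sum_{f\in F'}f\Big)\le1\qquad\text{for all }F'\subseteq F,
\end{equation}
then $\sum_{f\in F}f\le10gL|W|$ for the table $\Omega$.
\end{lemma}

The assumption on balls always holds for $r=\lceil\log_gN\rceil$.

\begin{proof}
A \emph{test} consists of a nonempty set $U'$ of groups, a seed for each of them, and subsets $U,A'\subseteq U'$. Its size is $|U'|$. Its terms are those whose owner is in $A'$ and whose scope lies in $U'$ and meets $U$. We consider only tests whose set of terms $F'$ satisfies the inequality in~\eqref{eq:moment}. This restriction does not depend on $\Omega$. A test \emph{fails} if its terms sum to more than $10L|U'|$. For a random table, this has probability at most $e^{-10L|U'|}$.

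Fix an input. Tests that read disjoint sets of cells fail independently. A family of tests of total size $t$ is described by $t$ symbols, each consisting of a group, a seed, two membership bits, and a bit marking the end of a test. So the probability that some cell-disjoint family of total size $t$ consists of failing tests is at most $(8N^9e^{-10L})^t\le2^{-t}$. Take a union bound over all $t\ge N^4+3$ and over the fewer than $2^{N^4+1}$ inputs. It shows that for some table, in every input, every cell-disjoint family of failing tests has total size below $N^4+3$. Let $\Omega$ be the first such table.

For a group $b$, take a canonical maximal cell-disjoint family of failing tests inside the ball of radius $r$ around $b$. Let $\Sigma_b$ be the set of seeds that this family uses. By maximality, every failing test in the ball uses a seed from $\Sigma_b$. Each group forbids the union of the sets $\Sigma_b$ over all $b$ within distance $r$ of it. These are at most $N(N^4+3)\le N^6$ seeds, and computing them takes $O(rh)$ rounds.

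To bound the sum, take $b\in W$ and grow balls $B_0,B_1,\dots$ around $b$ in the graph induced by $W$. Since $|B_r|\le g^r$, some $i<r$ has $|B_{i+1}|\le g|B_i|$. Consider the test with $U=B_i$, $U'=B_{i+1}$, $A'=A\cap U'$, and the chosen seeds. Its terms are exactly the terms of $F$ whose scope meets $B_i$. None of its seeds is in $\Sigma_b$, so these terms sum to at most $10L|B_{i+1}|\le10gL|B_i|$. Remove $B_i$ from $W$ and $A$, and repeat.
\end{proof}

\section{A Derandomized Color Trial}\label{sec:trial}

The goal of this section is the following lemma. Part (a) is used in Section~\ref{sec:local} and part (b) in Step~3.

\begin{lemma}[derandomized trial]\label{lem:trial}
Let $M\ge L^4$ be an integer. Let $X$ be a set of at most $m$ uncolored nodes, partitioned into at most $m/M^6$ groups. In each of the following settings there is a constant $\delta>0$ such that we can extend the coloring so that at most $(1-\delta)m$ nodes of $X$ remain uncolored with palette size at least $M^5$.
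\begin{enumerate}
\item[(a)] In $O(r+\log^*N)$ \LOCAL rounds, without knowing $m$, if palettes have size $M^{O(1)}$ and the following holds in some subgraph containing $G[X]$. Every group lies in a ball of radius $1$, and $|B(v,3r)|\le M^r$ for all $v\in X$.
\item[(b)] W.h.p.\ in $\Ot(r)$ \CONGEST rounds, where $r=\lceil\log_MN\rceil$, if $m\ge N/M^{17}$ and the groups lie in separate, vertex-disjoint trees of depth $O(\log L)$ with at most $N/M^{16}$ nodes in total.
\end{enumerate}
\end{lemma}

\subsection{Algorithm Description}

Every node $v\in X$ holds a set $Q(v)\subseteq\Psi(v)$ of \emph{candidates}. The \emph{load} of a candidate $c$ of $v$ is $\sum_u1/|Q(u)|$, summed over the neighbors $u\in X$ that have a candidate conflicting with $c$. The candidates are \emph{$a$-bounded} if the average load over $Q(v)$ is at most $a$ for every $v\in X$. The full palettes are $1$-bounded, since each neighbor adds at most $1/|\Psi(v)|$ to this average.

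The next procedure reduces the number of candidates. Here $a$ and $\eps>0$ are constants.

\begin{algorithm}[H]\caption{\textsc{Thin}$(K)$, for $a$-bounded candidates with all $|Q(v)|\ge4K$}
\begin{algorithmic}[1]
\STATE Each node discards its candidates of load above $2a$, and then fewer than $K$ others so that $K$ divides $|Q(v)|$. It splits $Q(v)$ into $K$ equal \emph{blocks}. Put $\alpha=8a$ and $\tau=(2\alpha+2)/\eps$.
\STATE Each node \emph{picks} one candidate from each block, by one of the methods of Section~\ref{ssec:pick}.
\STATE A pick is \emph{crowded} if it conflicts with more than $\tau K$ picks of nodes with smaller ID. The new set $Q(v)$ consists of the picks of $v$ that are not crowded.
\STATE Remove from $X$ the nodes with $|Q(v)|<K/2$, and then those with average load above $8\tau/\eps$.
\end{algorithmic}
\end{algorithm}

Line 1 keeps at least a quarter of each set $Q(v)$, so afterwards every load is at most $\alpha$. The output is $(8\tau/\eps)$-bounded. Call the picks \emph{good} if at most $2\eps Km$ of them are crowded.

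\begin{lemma}\label{lem:thin}
If the picks are good, then \textsc{Thin} removes at most $5\eps m$ nodes.
\end{lemma}
\begin{proof}
At most $4\eps m$ nodes have more than $K/2$ crowded picks. Among the other nodes, the picks that are not crowded form at most $\tau K^2m$ conflicting pairs. Each pair adds at most $8/K^2$ to the sum of the average loads. Hence at most $\eps m$ nodes have average load above $8\tau/\eps$.
\end{proof}

\subsection{Three Ways to Obtain Good Picks}\label{ssec:pick}

An edge $e$ is \emph{owned} by its endpoint with the larger ID. Let $y_e$ be the number of conflicting pairs of picks along $e$. Let $\bar y_e$ be its expectation when the picks of the other endpoint are fixed and the owner picks uniformly from each block. A candidate of $v$ is then picked with probability $K/|Q(v)|$. So each pick contributes at most $K$ times its load to $\sum_e\bar y_e$, and \emph{for every choice of picks},
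\begin{equation}\label{eq:mean}
\sum_e\bar y_e\le\alpha K^2m .
\end{equation}

Let $E'$ be a set of edges such that each candidate of each node $v$ has conflicts along at most $\Lambda$ edges of $E'$ owned by $v$. Reveal independent uniform picks block by block, in order of increasing ID. Lemma~\ref{lem:seq} then gives
\begin{equation}\label{eq:edges}
\E\exp\Big(\sum_{e\in E'}f_e\Big)\le1,\qquad\text{where }f_e=\frac{y_e-2\bar y_e}{\Lambda}.
\end{equation}
This remains true if the nodes that own no edge of $E'$ have arbitrarily correlated picks, independent of the other picks, because we can reveal those first.

\begin{lemma}[random picks]\label{lem:random}
If $Km\ge LN$, then independent uniform picks are good w.h.p.
\end{lemma}
\begin{proof}
For a pick with $Y$ conflicts with picks of nodes of smaller ID, let $\xi=\min\{1,Y/(\tau K)\}$. A crowded pick has $\xi=1$. By Lemma~\ref{lem:seq} and~\eqref{eq:mean}, w.h.p.\ $\sum\xi\le2\alpha Km/\tau+\kappa N\le2\eps Km$.
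\end{proof}

In the \CONGEST versions of the next two lemmas, the nodes draw fresh names, with weight $1/(\eps m)$ on $X$ and weight $0$ elsewhere. Then $|D\cap X|<\eps m$ w.h.p. We apply Lemma~\ref{lem:sim} with $\rho=1$ and $w_0=1/\eps$. No node overflows, so both endpoints of a simulated edge are reliable whenever its owner is outside $D$. In \LOCAL, the names are the IDs and $D=\emptyset$. In both models it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{e\text{ owned by a node outside }D}y_e\ \le\ (2\alpha+2)K^2m .
\end{equation}
Indeed, the nodes outside $D$ then have at most $\eps Km$ crowded picks, and the nodes in $D$ have at most $\eps Km$ picks altogether.

\begin{lemma}[one seed per node]\label{lem:parts}
Let $K\ge M^4$, and let all blocks have size at most $M^2$. In both settings of Lemma~\ref{lem:trial}, good picks can be found in $O(r)$ rounds.
\end{lemma}
\begin{proof}
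Every node has at most $KM^2$ candidates. As loads are at most $\alpha$, every candidate has at most $\alpha KM^2$ conflicts, and every node has at most $\alpha K^2M^4$. We divide the edges that carry a conflict into \emph{parts}.

An edge is \emph{heavy} if it carries at least $M^7$ conflicts. Each heavy edge is a part by itself, with $\Lambda=1$. There are at most $\alpha K^2m/M^3$ heavy edges.

The other edges go into $P=\lceil K^2/M^3\rceil$ \emph{light} parts. Each node distributes the edges it owns so that every part receives $O(M^7)$ of them, and so that each of its candidates has at most $\Lambda=O(L+KM^2/P)$ conflicts along the edges it puts into any one part. A random distribution has these properties with positive probability, by Lemma~\ref{lem:seq} and a union bound over $\poly(N)$ conditions. The node finds one by exhaustive search.

Apply Lemma~\ref{lem:seed} to every part, with single nodes as groups, names as keys, terms $f_e$, and $g=M$. All parts use the same names and the same table. A node lies in fewer than $N$ parts, so some seed is forbidden for it in none of them. It reads its picks from the tape of that seed.

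In \CONGEST, a heavy edge is known to both endpoints and needs no simulation. A light part is described by $O(M^{14}|X|)$ words, so it is small. The parts are edge-disjoint, and therefore all simulations run in parallel. A node that obtains no set of at most $N^6$ seeds from a simulation forbids nothing for that part.

In each part, let $W$ be the set of reliable nodes (all nodes, if nothing is simulated), and let $A$ be the set of nodes outside $D$. The keys of $A$ are unique, so \eqref{eq:edges} gives~\eqref{eq:moment}. Multiply the conclusion of Lemma~\ref{lem:seed} by $\Lambda$, sum over the parts, and use~\eqref{eq:mean}. The left side of~\eqref{eq:goal} is at most
\[
2\alpha K^2m+20ML\cdot\frac{\alpha K^2m}{M^3}+10MLm\cdot O(PL+KM^2).
\]
Since $K\ge M^4$ and $M\ge L^4$, the last two terms are $o(K^2m)$.
\end{proof}

\begin{lemma}[one seed per group]\label{lem:groups}
Let $K=1$, and let all $|Q(v)|\le M^4$. In both settings of Lemma~\ref{lem:trial}, good picks can be found within the time stated there.
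\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:seed} to the given groups, with distinct keys taken from the IDs. Use the terms $f_e$ with $\Lambda=\alpha M^4$, take $g=M$, and let $A=W$ be the set of all groups. In setting (a), the groups within distance $r$ of the group of $v$ all meet $B(v,3r)$, so there are at most $M^r$ of them. Every group takes its first allowed seed. By~\eqref{eq:mean} and~\eqref{eq:edges},
\[
\sum_ey_e\le2\alpha m+\alpha M^4\cdot10ML\cdot m/M^6\le(2\alpha+1)m .
\]
In \CONGEST, simulate this on the graph formed by the trees and the edges that carry a conflict. It has $O(M^8)$ words per node, so it is small. The reliable nodes make the same picks as in one execution of the \LOCAL algorithm, which gives~\eqref{eq:goal}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:trial}}

\begin{proof}
In setting (a), let $J\ge6$ be a constant such that all palettes are smaller than $M^J$. In setting (b), let $J=19$. Put $\eps=1/(20J^2)$.

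For $j=J,J-1,\dots,5$ in turn, let $X_j$ be the set of uncolored nodes of $X$ whose current palette size lies in $[M^j,M^{j+1})$, with no upper limit for $j=J$. Starting from the full palettes, run \textsc{Thin} on $X_j$ with
\[
K=M^{j-1},\ M^{j-2},\ \dots,\ M^4,\ 1 .
\]
The first call on $X_J$ occurs only in setting (b). It uses Lemma~\ref{lem:random}, which applies because $M^{18}m\ge LN$. The call with $K=1$ uses Lemma~\ref{lem:groups}. In all other calls the blocks have size at most $M^2$, and we use Lemma~\ref{lem:parts}.

By Lemma~\ref{lem:thin}, these calls remove at most $5\eps mJ=m/(4J)$ nodes from $X_j$. Each surviving node has one candidate, and this candidate has $O(1)$ conflicts. A maximal independent set of the conflict graph takes $O(\log^*N)$ rounds~\cite{Linial} and contains a constant fraction of the survivors. Its nodes adopt their candidates.

Palettes only shrink, so every node of $X$ that ends uncolored with palette size at least $M^5$ belonged to some $X_j$. If there are more than $m/2$ such nodes, then some $X_j$ had at least $m/(2J)$ nodes, and $\Omega(m)$ nodes were colored.
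\end{proof}

\section{Steps 2 and 3: Coloring the Components}\label{sec:stages}

\begin{lemma}[Step 2]\label{lem:boost}
In $\Ot(1)$ \CONGEST rounds, w.h.p., the number of uncolored nodes in each component can be reduced to at most $N/L^{64}$.
\end{lemma}
\begin{proof}
Compute a proper $O(N^2)$-coloring~\cite{Linial}, and put $K=L^{65}$. We first show how to color a constant fraction of a set $X$ that has $a$-bounded candidates, with $a=O(1)$ and all $|Q(v)|\le4K$.

Let each node propose a uniform candidate with probability $1/(a+1)$. Let $U$ count the proposals and $C$ the conflicting pairs of proposals. Then $\E C\le\E U/2$, so Fact~\ref{f:round} yields proposals with $U-C=\Omega(|X|)$. Withdraw one proposal of each conflicting pair and adopt the rest. The rounding takes $O(\log^2L)$ rounds on a graph with degrees and input sizes $\poly(L)$. A complete view of this depth has $2^{O(\log^3L)}=o(N)$ bits, so the rounding runs in \CONGEST.

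Now suppose that at most $m$ nodes are uncolored, where $m\ge N/L^{64}$. On the nodes with palette size at least $4K$, run \textsc{Thin}$(K)$ with $\eps=1/40$ and random picks, and then round as above. Lemma~\ref{lem:random} applies, so \textsc{Thin} removes at most $m/8$ nodes. Next, round on the nodes whose palettes now have size below $4K$, using the full palettes. Either at most $m/2$ nodes remain uncolored, or one of the two sets had at least $m/4$ nodes and $\Omega(m)$ nodes were colored. Thus $m$ drops by a constant factor, and $O(\log L)$ repetitions suffice.
\end{proof}

\begin{lemma}[Step 3]\label{lem:stage}
Let $M\ge L^4$ and $M^{16}\le N$, and let $T(N)\le L^{3/2}$. In $\Ot(T(N)+L)$ \CONGEST rounds, w.h.p., the number of uncolored nodes in each component can be reduced from at most $N/M^{16}$ to at most $N/M^{17}$.
\end{lemma}
\begin{proof}
Let $X$ be the set of nodes of degree at least $M^7$. Corollary~\ref{cor:sim}(ii) partitions $X$ into at most $N/M^{23}$ groups. Apply Lemma~\ref{lem:trial}(b) repeatedly with these groups, starting from $m=N/M^{16}$. After each application, multiply $m$ by $1-\delta$, and delete from $X$ the colored nodes and those with palette size below $M^5$. Deleted nodes continue to relay messages in their trees. The hypotheses hold as long as $m\ge N/M^{17}$. So $O(\log M)$ applications, taking $\Ot(L)$ rounds in total, give $|X|\le N/M^{17}$.

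Every uncolored node outside $X$ now has degree below $M^7$, and Corollary~\ref{cor:sim}(i) colors all of them. This is the only use of the $T(N)$-round algorithm. If Lemma~\ref{lem:pre} produced a list coloring instance, then that algorithm is run only on list coloring instances.
\end{proof}

\section{A Faster Deterministic Algorithm in the LOCAL Model}\label{sec:local}

We prove Theorem~\ref{thm:local}. Two tools are needed: a quick way to form large groups, and a way to derandomize many rounds at once.

\subsection{Forming Large Groups}

The following lemma uses the idea of pipelined sampling from Ghaffari and Grunau~\cite{GG23,GG24}. We need a version whose runtime does not grow with $L$.

\begin{lemma}\label{lem:hit}
Let $z$ be sufficiently large and $Y\subseteq Z_0$. Suppose every $v\in Y$ has at least $2^z$ nodes of $Z_0$ within distance $\rho$. Then in $\Ot(\rho z)$ rounds, $Y$ can be partitioned into at most $2^{-z/20}|Z_0|$ groups, each contained in the ball of radius $\rho$ around a node of $Z_0$.
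\end{lemma}
\begin{proof}
Put $q=2^{13}$ and $k=\lfloor z/18\rfloor$. The sets $Z_1,\dots,Z_k$ start empty. Each $v\in Y$ has a level $\ell(v)$, initially $0$, and a set $A_v\subseteq Z_{\ell(v)}\cap B(v,\rho)$, initially all of $Z_0\cap B(v,\rho)$.

In each step, for all $i<k$ in parallel, some elements of $Z_i$ are \emph{promoted}, that is, added to $Z_{i+1}$. A node $v$ with $\ell(v)<k$ first forms $\lfloor|A_v|/q\rfloor$ disjoint packs of size $q$ in $A_v$. If at least a tenth of its packs contain an element promoted from $Z_{\ell(v)}$, then $v$ advances one level and keeps only the promoted elements of $A_v$. An advance shrinks $A_v$ by a factor of at most $20q<2^{18}$. So packs always exist, and $A_v$ never becomes empty.

After $t$ steps, define the potential $\Phi=\Phi_1+\Phi_2$ by
\[
\Phi_1=\sum_{v:\,\ell(v)<k}2^{-\ell(v)},\qquad\Phi_2=2^{-t}\sum_{i=0}^kq^i|Z_i| .
\]
Let $y$ be the number of promoted elements in a pack, and note that $y-\binom y2\le[y\ge1]$. Let $U$ be the sum, over the nodes with $\ell(v)<k$, of $2^{-\ell(v)-1}$ times the average of $y$ over the packs of $v$. Let $C$ be the same sum with $\binom y2$ in place of $y$, plus $2^{-t-1}q^{i+1}$ for each element promoted from $Z_i$. The indicator that $v$ advances is at least the fraction of its packs with $y\ge1$, minus $0.1$. Hence the next potential is at most $1.05\Phi_1+\Phi_2/2-(U-C)$.

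Independent promotions with probability $1/(2q)$ give $\E U=\Phi_1/4$ and $\E C\le\Phi_1/16+\Phi_2/4$. By~\eqref{eq:round}, in $\Ot(\rho)$ rounds we find promotions that multiply $\Phi$ by at most $0.9$.

After $14k$ steps, $\Phi\le2|Z_0|4^{-k}$. Then at most $2|Z_0|2^{-k}$ nodes are below level $k$, and $|Z_k|\le2|Z_0|2^{-k}$. Each node at level $k$ joins the group of an element of $A_v$, and each other node forms its own group.
\end{proof}

\subsection{Derandomizing Many Rounds at Once}

\begin{lemma}\label{lem:process}
Consider a randomized algorithm on a set $X$ that is partitioned into $s$ groups with distinct keys. Whether a node \emph{fails} is determined by the input and the random choices within distance $t$ in $G[X]$. Give each node one term, whose scope consists of the groups that meet this ball. Then one application of Lemma~\ref{lem:seed}, with parameter $g$, finds choices for which the number of failing nodes is at most
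\begin{enumerate}
\item[(i)] $(e^{-\beta}|X|+10gLs)/\beta$, if for every set $S$ all nodes of $S$ fail with probability at most $e^{-2\beta|S|}$;
\item[(ii)] $2p|X|+10gLs\chi$, if every node fails with probability at most $p$ and balls of radius $2t$ have at most $\chi$ nodes.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I_v$ indicate that $v$ fails. It suffices to give terms $f_v$ that satisfy~\eqref{eq:moment}.

For (i), take $f_v=\beta I_v-e^{-\beta}$. For $X'\subseteq X$, expanding the product gives
\[
\E\prod_{v\in X'}e^{\beta I_v}\le\E\prod_{v\in X'}(1+e^\beta I_v)\le(1+e^{-\beta})^{|X'|}\le\exp(e^{-\beta}|X'|).
\]

For (ii), take $f_v=(I_v-2p)/\chi$. Split $X'$ into $\chi$ classes whose members have pairwise distance above $2t$. Within a class the $I_v$ are independent, and $\E e^{I_v-2p}\le1$. H\"older's inequality over the classes gives~\eqref{eq:moment}.
\end{proof}

We apply part (ii) to the following algorithm, which is a form of the fast degree reduction of~\cite{HKMT}, followed by a multi-color trial as in~\cite{SW}. In a \emph{$K$-color trial}, each participant picks $K$ independent uniform colors from its palette. It adopts one that conflicts with no pick of a participating neighbor of smaller ID, if there is one.

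\begin{lemma}\label{lem:halve}
Let all palettes have size at most $2^x$, where $L^{1/6}\le x\le L$. There is a randomized $O(x\log x)$-round algorithm that always produces a valid partial coloring and, with probability at least $1-1/N$, leaves no uncolored node with palette size above $2^{x/2}$.
\end{lemma}
\begin{proof}
Let $d$ run down through the powers of two in $(2^{x/2-1},2^x]$. Assume that all palettes are smaller than $2d$. A node participates as long as it is uncolored and its palette size is at least $d$. Split the participants randomly into $64$ sets, to be handled one after another. We use Lemma~\ref{lem:seq} with $s=L^2$ throughout.

Within a set, degrees are at most $d/16+L^2\le d/8$. If they are at most $a$, then a $1$-color trial fails at a node with probability at most $a/d$, given the earlier picks. So the degrees drop to at most $2a^2/d+L^2\le\max\{4a^2/d,2L^2\}$. The ratio $4a/d$ starts at most $1/2$ and is squared by each trial. After $O(\log x)$ trials, the degrees are at most $2L^2$.

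In a final $L^2$-color trial, the neighbors of a node block at most $2L^4\le d/2$ of its colors. It fails with probability at most $2^{-L^2}$. A union bound over all nodes and steps completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\begin{proof}
Trim the palettes, so that they have size at most $2^L$. For $x=L,L/2,L/4,\dots$, as long as $x\ge L^{1/6}$, we reduce the largest palette size from $2^x$ to $2^{x/2}$ in $\Ot(L^{4/3})$ rounds.

Once this is done, form the graph on the pairs $(v,c)$ with $c\in\Psi(v)$, in which conflicting colors, and colors of the same node, are adjacent. Its degree is $O(2^{L^{1/6}})$. Each neighbor blocks at most one color of a node, so a maximal independent set of this graph colors every node. By Fact~\ref{f:mis}, it takes $\Ot(L^{4/3})$ rounds.

It remains to handle one value of $x$. Let $X$ be the set of uncolored nodes with palette size above $2^{x/2}$, and put
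\[
M=\lfloor2^{x/1200}\rfloor,\qquad r=\min\big\{\lceil L^{1/3}\log^2L\rceil,\ \lceil L/\log M\rceil\big\},\qquad z=r\log M\le2L .
\]
We describe an iteration that shrinks $X$ by a factor $2^{\Omega(z)}$, so that $O(L/z)$ iterations empty it. Call $v\in X$ \emph{slow} if its ball of radius $3r$ in $G[X]$ has at most $2^z=M^r$ nodes at the start of the iteration. Otherwise call it \emph{fast}.

\emph{Fast nodes.} By Lemma~\ref{lem:hit}, in $\Ot(rz)$ rounds they form at most $2^{-z/20}|X|$ groups of radius $3r$. We apply Lemma~\ref{lem:process} with $g=2^{z/80}$ to an $O(t)$-round algorithm on the fast nodes. This takes $O((r+t)L/z)$ rounds. The algorithm depends on $x$.
\begin{itemize}
\item If $x\ge L^{1/3}$, we use $t=\lceil z\rceil$ ordered trials, and a node fails if it stays uncolored. By Lemma~\ref{lem:ordered}, part (i) applies with $\beta=t/64$. Here $z=\Omega(L^{2/3})$, so the cost over all iterations is $O(L^2/z)=O(L^{4/3})$.
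\item If $x<L^{1/3}$, we use Lemma~\ref{lem:halve}, and a node fails if it stays in $X$. Here $t=O(x\log x)=O(r)$ and $z=\Theta(xL^{1/3}\log^2L)$. Part (ii) applies with $p=1/N$ and $\chi=2^{O(x^2\log x)}=2^{o(z)}$. The cost over all iterations is $O(rL^2/z^2)=O(L^2/(rx^2))=O(L^{4/3})$.
\end{itemize}
In both cases, at most $2^{-\Omega(z)}|X|$ fast nodes stay in $X$.

\emph{Slow nodes.} Repeat the following $2r$ times. Let $Y$ be the set of slow nodes still in $X$. Let $Y_1$ consist of those with at least $2^{x/8}$ neighbors in $Y$, and let $Y_2=Y\setminus Y_1$.
\begin{itemize}
\item Lemma~\ref{lem:hit} with $\rho=1$ partitions $Y_1$ into at most $2^{-x/160}|Y|\le|Y|/M^7$ groups. Apply Lemma~\ref{lem:trial}(a) $O(\log M)$ times, starting from $m=|Y|$. Its hypotheses hold as long as $m\ge|Y|/M$. Since $M^5\le2^{x/2}$, at most $|Y|/M$ nodes of $Y_1$ stay in $X$.
\item On the nodes of $Y_2$ still in $X$, consider a $K$-color trial with $K=\lceil2^{x/8}\rceil$. The earlier neighbors of a node block less than an $e^{-2}$ fraction of its palette. Revealing the picks in ID order shows that all nodes of a set $S$ fail with probability at most $e^{-2K|S|}$. Apply Lemma~\ref{lem:process}(i) with single nodes as groups, $\beta=K$, and $g=M$. Radius $r$ suffices because the nodes are slow. At most $(1+10ML)|Y|/K\le|Y|/M$ nodes fail.
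\end{itemize}
One repetition takes $\Ot(r\log M)=\Ot(z)$ rounds and multiplies $|Y|$ by at most $2/M\le M^{-1/2}$. Thus, after $\Ot(rz)$ rounds, at most $2^{-z}|X|$ slow nodes stay in $X$.

The terms $\Ot(rz)$ sum to $\Ot(rL)=\Ot(L^{4/3})$ over the $O(L/z)$ iterations. There are $O(\log L)$ values of $x$, which proves the theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACK} S.~Assadi, Y.~Chen, S.~Khanna. Sublinear algorithms for $(\Delta+1)$ vertex coloring. SODA 2019.
\bibitem{Awe} B.~Awerbuch. Complexity of network synchronization. J.~ACM, 1985.
\bibitem{LB} A.~Balliu, S.~Brandt, F.~d'Amore, K.~Kashyap, F.~Kuhn, Y.~Maus, D.~Olivetti, G.~Schmid, J.~Suomela. A lower bound for distributed vertex coloring. arXiv:2612.21181, 2026.
\bibitem{BEPS} L.~Barenboim, M.~Elkin, S.~Pettie, J.~Schneider. The locality of distributed symmetry breaking. J.~ACM, 2016.
\bibitem{CKP} Y.-J.~Chang, T.~Kopelowitz, S.~Pettie. An exponential separation between randomized and deterministic complexity in the LOCAL model. SIAM J.~Comput., 2019.
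\bibitem{CLP} Y.-J.~Chang, W.~Li, S.~Pettie. Distributed $(\Delta+1)$-coloring via ultrafast graph shattering. SIAM J.~Comput., 2020.
\bibitem{DP} Z.~Dvo\v{r}\'ak, L.~Postle. Correspondence coloring and its application to list-coloring planar graphs without cycles of lengths 4 to 8. J.~Combin.\ Theory Ser.~B, 2018.
\bibitem{FGGKR} S.~Faour, M.~Ghaffari, C.~Grunau, F.~Kuhn, V.~Rozho\v{n}. Local distributed rounding: generalized to MIS, matching, set cover, and beyond. SODA 2023. arXiv:2209.11651.
\bibitem{Gha19} M.~Ghaffari. Distributed maximal independent set using small messages. SODA 2019.
\bibitem{GG23} M.~Ghaffari, C.~Grunau. Faster deterministic distributed MIS and approximate matching. STOC 2023. arXiv:2303.16043.
\bibitem{GG24} M.~Ghaffari, C.~Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. FOCS 2024. arXiv:2410.19516.
\bibitem{GG26} M.~Ghaffari, C.~Grunau. Faster deterministic distributed matching: breaking the log-squared barrier. arXiv:2612.31570, 2026.
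\bibitem{GK} M.~Ghaffari, F.~Kuhn. Deterministic distributed vertex coloring: simpler, faster, and without network decomposition. FOCS 2021. arXiv:2011.04511.
\bibitem{HKMT} M.~M.~Halld\'orsson, F.~Kuhn, Y.~Maus, T.~Tonoyan. Efficient randomized distributed coloring in CONGEST. STOC 2021. arXiv:2012.14169.
\bibitem{HKNT} M.~M.~Halld\'orsson, F.~Kuhn, A.~Nolin, T.~Tonoyan. Near-optimal distributed degree+1 coloring. STOC 2022.
\bibitem{HNT21} M.~M.~Halld\'orsson, A.~Nolin, T.~Tonoyan. Ultrafast distributed coloring of high degree graphs. arXiv:2105.04700, 2021.
\bibitem{HNT22} M.~M.~Halld\'orsson, A.~Nolin, T.~Tonoyan. Overcoming congestion in distributed coloring. PODC 2022. arXiv:2205.14478.
\bibitem{HPZZ} D.~Huang, S.~Pettie, Y.~Zhang, Z.~Zhang. The communication complexity of set intersection and multiple equality testing. SIAM J.~Comput., 2021.
\bibitem{Linial} N.~Linial. Locality in distributed graph algorithms. SIAM J.~Comput., 1992.
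\bibitem{RG} V.~Rozho\v{n}, M.~Ghaffari. Polylogarithmic-time deterministic network decomposition and distributed derandomization. STOC 2020.
\bibitem{SW} J.~Schneider, R.~Wattenhofer. A new technique for distributed symmetry breaking. PODC 2010.
\bibitem{Tani} S.~Tani. Compression of view on anonymous networks: folded view. IEEE Trans.\ Parallel Distrib.\ Syst., 2012.
\bibitem{YK} M.~Yamashita, T.~Kameda. Computing on anonymous networks, Part I. IEEE Trans.\ Parallel Distrib.\ Syst., 1996.
\end{thebibliography}

\appendix
\section{Concentration Bounds}

The first bound is the exponential-moment form of McDiarmid's bounded differences inequality.

\begin{lemma}\label{lem:mcd}
Let $Y$ be a function of independent variables, such that changing variable $u$ changes $Y$ by at most $c_u$. Then $\E e^{\lambda(Y-\E Y)}\le\exp(\lambda^2\sum_uc_u^2/8)$ for every real $\lambda$.
\end{lemma}

\begin{lemma}\label{lem:seq}
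Let $\xi_1,\xi_2,\ldots\in[0,1]$ be finitely many random variables, revealed in order. Let $\bar\xi_i$ be the expectation of $\xi_i$ given everything revealed before it. Then $\E\exp(\sum_i(\xi_i-2\bar\xi_i))\le1$. In particular, $\sum_i\xi_i\le2\sum_i\bar\xi_i+s$ with probability at least $1-e^{-s}$.
\end{lemma}
\begin{proof}
On $[0,1]$ we have $e^\xi\le1+2\xi$. So the conditional expectation of $e^{\xi_i}$ is at most $e^{2\bar\xi_i}$. Induction gives the first claim, and Markov's inequality gives the second.
\end{proof}

\end{document}
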